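\documentclass[12pt,a4paper]{article}
\usepackage[a4paper,margin=18mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{conjecture}{Conjecture}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\newcommand{\Prob}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tri}{tri}

\title{Correspondence packing of triangle-free and clique-free covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
A full packing of a correspondence cover with $k$ colors at each vertex is a partition of all the colors into $k$ correspondence colorings. Suppose that every color conflicts with at most $D$ others. Zhang proved that $k=(1+o(1))D/\log D$ guarantees a full packing when the base graph is bipartite.

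We prove the same asymptotic bound for an arbitrary base graph, assuming only that the graph of conflicts is triangle-free, or more generally $K_{1,t,t}$-free for a fixed $t$. We also prove that $k\ge C_rD/\log D$ suffices when the graph of conflicts is $K_r$-free. This settles the triangle-free and the clique-free packing conjectures of Cambie, Cames van Batenburg, Davies, and Kang.
\end{abstract}

\section{Introduction}

Graphs are finite and simple, and logarithms are natural. We write $N(x)$ for the neighborhood of a vertex $x$ and $\Delta(H)$ for the maximum degree of $H$. A graph is $\Gamma$-free if it has no subgraph isomorphic to $\Gamma$.

A correspondence cover of a base graph $F$ is a graph $H$ whose vertex set is partitioned into nonempty independent sets $L(v)$, $v\in V(F)$. The edges between $L(u)$ and $L(v)$ must form a matching, which is empty unless $uv\in E(F)$. The vertices of $H$ are also called colors, and the sets $L(v)$ are the parts. We denote the part containing $x$ by $P_x$. When the base graph is unrestricted we speak simply of a cover. Thus a cover is a graph, partitioned into independent sets, in which no vertex has two neighbors in the same part.

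An independent transversal is an independent set with exactly one vertex in each part. A cover is $k$-fold if all its parts have size $k$, and a full packing is a partition of $V(H)$ into independent transversals. Confirming Conjecture~14 of Cambie, Cames van Batenburg, Davies, and Kang \cite{CCDK}, Zhang proved the following.

\begin{known}[Zhang {\cite[Theorem 1]{Zhang}}]\label{thm:known}
Let $D\ge\lceil e^{20}\rceil$ be an integer and let $k=\lceil D/(\log D-2\log\log D-6)\rceil$. Every $k$-fold correspondence cover $H$ of a bipartite graph with $\Delta(H)\le D$ has a full packing.
\end{known}

The proof orders the parts on one side at random and then treats each part on the other side separately. It therefore depends on the bipartition. Two further conjectures in \cite{CCDK} predict that a forbidden clique is enough.

\begin{conjecture}[{\cite[Conjectures 12 and 15]{CCDK}}]\leavevmode
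\begin{enumerate}
\item[(i)] There is $k=(1+o(1))D/\log D$ such that every $k$-fold correspondence cover of a triangle-free graph $F$ with $\Delta(F)\le D$ has a full packing.
\item[(ii)] For each $r\ge3$ there is $C_r$ such that, for $k=\lceil C_rD/\log D\rceil$, every $K_r$-free $k$-fold cover $H$ with $\Delta(H)\le D$ has a full packing.
\end{enumerate}
\end{conjecture}

We prove both statements, the first in a stronger form.

\begin{theorem}\label{thm:main}
Fix integers $t\ge1$ and $r\ge3$. Let $H$ be a $k$-fold cover with $\Delta(H)\le D$, where $D\ge2$. Then $H$ has a full packing in each of the following cases.
\begin{enumerate}
\item[(a)] $H$ is $K_{1,t,t}$-free, $D$ is sufficiently large in terms of $t$, and
\[
 k\ge\frac{D}{\log D-270\sqrt{\log D}}.
\]
\item[(b)] $H$ is $K_r$-free and $k\ge C_rD/\log D$, where $C_r$ depends only on $r$.
\end{enumerate}
\end{theorem}

For $t=1$, the assumption in (a) is that $H$ is triangle-free. A triangle of $H$ projects to a triangle of $F$, and $\Delta(H)\le\Delta(F)$. Hence (a) implies statement (i), as well as the asymptotic form of Theorem~\ref{thm:known}. Part (b) is statement (ii).

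The order $D/\log D$ is best possible, since complete bipartite graphs have covers with parts of size $(\frac12-o(1))D/\log D$ and no independent transversal \cite{Ber16}. We do not close the remaining factor of two in (a). A leading constant below $1$ would improve the bounds of Molloy \cite{Molloy} and Shearer \cite{Shearer} for triangle-free graphs of given maximum degree. For bipartite base graphs, Theorem~\ref{thm:known} retains a better second-order term and an explicit threshold for $D$.

We deduce Theorem~\ref{thm:main} from a version in which the part size is prescribed.

\begin{theorem}\label{thm:finite}
Fix $t\ge1$ and $r\ge3$. There is $c_r>0$, depending only on $r$, such that for all sufficiently large $n$ an $n$-fold cover $H$ has a full packing whenever
\begin{enumerate}
\item[(a)] $H$ is $K_{1,t,t}$-free and $\Delta(H)\le n(\log n-260\sqrt{\log n})$, or
\item[(b)] $H$ is $K_r$-free and $\Delta(H)\le c_rn\log n$.
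\end{enumerate}
\end{theorem}

\subsection{Related results}

Without a forbidden subgraph, Chakraborti and Tran \cite{CT} obtained almost full packings from parts of size $(1+o(1))D$, and Zhang \cite{ZhangOre} obtained full packings. To our knowledge, this was also the best previous bound for triangle-free covers.

More is known about a single independent transversal. For triangle-free base graphs of maximum degree $D$, Bernshteyn \cite{Ber19} showed that parts of size $(1+o(1))D/\log D$ suffice, extending work of Johansson \cite{Johansson} and Molloy \cite{Molloy}. Cambie and Kang \cite{CK} proved this bound in terms of $\Delta(H)$ for bipartite base graphs and conjectured it in the triangle-free case. Anderson, Bernshteyn, and Dhawan proved it for $K_{t,t}$-free covers \cite{ABD1} and obtained the constant $4$ for $K_{1,t,t}$-free covers \cite{ABD2}. They also conjectured that $O_\Gamma(D/\log D)$ suffices for $\Gamma$-free covers, for every fixed $\Gamma$. Theorem~\ref{thm:main} implies both conjectures. A recent preprint of OpenAI \cite{OA1}, building on \cite{OA2}, proves the bound $O_r(D/\log D)$ for $K_r$-free base graphs of maximum degree $D$. Deng, Tang, and Yang \cite{DTY} obtained the constant $1$ for ordinary coloring of $K_{t,t,t}$-free graphs. They also report a theorem of Davies and Tan giving the constant $1$ for correspondence coloring of $K_{1,t,t}$-free graphs.

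Our proof uses several earlier ideas. The weighted nibble is Johansson's. The use of convexity to handle fluctuating neighborhood weights is inspired by Martinsson and Steiner \cite{MS}. The reserved matchings in Section~\ref{sec:final} are a random version of Montgomery's robustly matchable graphs \cite{Montgomery}.

Lemma~\ref{lem:adjust}, which is needed only for (b), is a variant of the local weight adjustment lemma of \cite{OA1}. The multipliers, the dropping of weight, the dual prices and their levels, the threshold sets and the splitting of vertices all come from \cite{OA1,OA2}. The statement in \cite{OA1} does not bound the total weight affected by one operation, and we need such a bound because $\Delta(F)$ is unrestricted. We therefore give a complete proof, in which elementary region growing replaces their entropy argument for random walks.

\subsection{Proof outline}

The main step is Proposition~\ref{prop:spread}. It produces one independent transversal that takes nearly its proportional share of each set in a prescribed family. Each color has a weight, which bounds the rate at which it is chosen, and a share, which represents its remaining chance of being chosen. The share is bounded by the weight times a potential that is convex in the weight of the neighborhood. This lets us preserve every share exactly in expectation, although the weights of individual neighborhoods need not be concentrated. The shares in a part add up to slightly less than one, so the part also makes a provisional choice at a small extra rate. We show that it receives some color before its shares run out.

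Triangles make neighborhood weights grow. Section~\ref{sec:triangles} shows that this effect is negligible in case (a) and can be offset in case (b). Proposition~\ref{prop:spread} is proved in Section~\ref{sec:spread}.

In Section~\ref{sec:final} we view a packing as $n$ rows, each an independent transversal. We first reserve a few colors and a few rows for each part, with a robust matching property between them. We then fill most rows in batches. By Proposition~\ref{prop:spread}, degrees among the unused colors shrink as fast as the parts do. The few remaining unreserved colors go into the last rows, and the reserved matchings finish the packing.

\section{Probability estimates}\label{sec:prob}

From now on $n$ is sufficiently large in terms of $r$ and $t$, and
\[
 Z=e^{\sqrt{\log n}},\qquad K=\lceil\log^3n\rceil .
\]
Thus $Z=n^{o(1)}$, while $\exp((\log\log n)^5)=Z^{o(1)}$. An event is \emph{rare} if its probability is at most $e^{-K/10}$. For a function $f$ on vertices and a set $S$, put $f(S)=\sum_{x\in S}f(x)$. We write $u_+=\max\{u,0\}$ and $\log^+u=\log\max\{u,1\}$.

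Call two parts of a cover adjacent if an edge joins them. This defines a distance between parts.

\begin{lemma}\label{lem:local}
Let $H$ be a cover with parts of size at most $n$ and $\Delta(H)\le n^2$. Consider independent random variables, each located at a part, and finitely many rare events. Suppose that each event is attached to at most $n^2$ parts and is determined by variables within distance $2\log n$ of these parts. Suppose also that $n^{O(1)}$ events are attached to any one part. Then with positive probability none of the events occurs.
\end{lemma}

\begin{proof}
A part is adjacent to at most $n^3$ others. Hence each event shares variables with at most $\exp(O(\log^2n))$ other events, and the symmetric Lov\'asz local lemma applies.
\end{proof}

Besides Chernoff's bound, we use two standard inequalities.

\begin{lemma}\label{lem:conc}\leavevmode
\begin{enumerate}
\item[(i)] Let $X$ be a function of independent variables $\xi_i$, each with a designated default value. Suppose that changing $\xi_i$ from its default to $\zeta$ always changes $X$ by at most $c_i(\zeta)\le c$, and that $\sum_i\E c_i(\xi_i)\le V$. Then, for $u>0$,
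\[
 \Prob(|X-\E X|\ge u)\le2\exp\left(-\frac{u^2}{2cV+2cu}\right).
\]
\item[(ii)] Let $X_i\in[0,c]$ be adapted to a filtration $(\mathcal F_i)$, and put $\Sigma=\sum_i\E[X_i\mid\mathcal F_{i-1}]$. Then $\Prob(\sum_iX_i>2\Sigma+cK)\le e^{-K}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), the $i$th increment of the Doob martingale is obtained by centering a variable of absolute value at most $c_i(\xi_i)$. It is bounded by $2c$ and has conditional variance at most $c\,\E c_i(\xi_i)$. Apply Freedman's inequality \cite{Freedman}. In (ii), the bound $e^u\le1+2u$ on $[0,1]$ gives $\E\exp((\sum_iX_i-2\Sigma)/c)\le1$. Apply Markov's inequality.
\end{proof}

\section{Weighted triangles}\label{sec:triangles}

In this section $\frac13\log n\le\Lambda\le\log n$, and $G$ is a graph with positive vertex weights $W$. Define
\[
 Y(x)=W(N(x)),\qquad T(x)=\sum_{y\in N(x)}W(y)\,W(N(x)\cap N(y)).
\]
We call $Y(x)$ the \emph{load} of $x$.

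\begin{lemma}\label{lem:kst}
If $G$ is $K_{1,t,t}$-free and all weights are at most $\eta$, then $T(x)\le(2t^2\eta)^{1/t}\,Y(x)^{2-1/t}$.
\end{lemma}

\begin{proof}
Write $Y=Y(x)$ and $d(y)=W(N(x)\cap N(y))$. Expand $\sum_{y\in N(x)}W(y)d(y)^t$ as a sum over $t$-tuples in $N(x)$. A tuple of distinct vertices has fewer than $t$ common neighbors in $N(x)$, so these tuples contribute at most $t\eta Y^t$. Tuples with a repetition contribute at most $t^2\eta Y^t$. H\"older's inequality finishes the proof.
\end{proof}

A set $U$ of vertices is \emph{local} if its vertices are at pairwise distance at most $\log n$ and
\[
 \one_U\le\sum_y\beta(y)\one_{N(y)}\quad\text{for some }\beta\ge0\text{ with }\sum_y\beta(y)\le Z.
\]
Subsets and homomorphic images of local sets are local. A \emph{move} is a function $m:V(G)\to[0,Z]$ whose \emph{support} $\{x:m(x)\ne1\}$ is nonempty and local. Put $f(u)=u\log u$ for $u\ge1$ and $f(u)=1-u$ for $0\le u\le1$. The cost of $m$ at $x$ is
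\[
 c_m(x)=f(m(x))+(m(x)-1)\sum_{y\in N(x)}W(y)(m(y)-1).
\]

\begin{lemma}\label{lem:adjust}
For each $r\ge3$ there is $B\ge1$ with the following property. If $G$ is $K_r$-free and all loads are at most $\Lambda$, then there are finitely many moves $m$ with rates $\rho_m\ge0$, and numbers $\alpha(x)\ge0$, such that every vertex $x$ satisfies
\begin{align}
 T(x)+\sum_m\rho_mc_m(x)+\Lambda\alpha(x)-\sum_{y\in N(x)}W(y)\alpha(y)&\le B\Lambda,\label{eq:adjust}\\
 \alpha(x)+\sum_{m:\,m(x)\ne1}\rho_m&\le5\Lambda^2.\label{eq:rates}
\end{align}
\end{lemma}

The proof needs two lemmas. The recursion in the first goes back to Ajtai, Erd\H os, Koml\'os, and Szemer\'edi \cite{AEKS}.

\begin{lemma}\label{lem:sparse}
Let $r\ge2$ and $M\ge1$, and let $G$ be $K_r$-free with total weight at most $M$. There is a random function $\xi:V(G)\to[0,(2^rM)^{r-2}]$, with finitely many outcomes, such that $\E\xi(x)=1$ for all $x$ and $\sum_{y\in N(x)}W(y)\xi(y)\le1$ whenever $\xi(x)>0$.
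\end{lemma}

\begin{proof}
For $r=2$ take $\xi=1$. For $r\ge3$, repeatedly remove from the current graph a neighborhood of weight greater than $1/2$. This gives $K_{r-1}$-free sets $V_1,V_2,\ldots$ and a remainder $V_0$ in which all loads are at most $1/2$. With probability $1/2$ put $\xi=2\cdot\one_{V_0}$. For $i\ge1$ let $\sigma_i=2M/W(V_i)\le4M$. With probability $1/\sigma_i$ put $\xi=\sigma_i\xi_i$ on $V_i$ and $\xi=0$ elsewhere, where $\xi_i$ is given by induction for the weights $\sigma_iW$ on $V_i$. With the remaining probability put $\xi=0$. The upper bound holds because $4M(2^{r-1}\cdot2M)^{r-3}\le(2^rM)^{r-2}$.
\end{proof}

Let $F$ be any graph with positive vertex weights $q$. The mass of an edge or triangle is the product of its vertex weights. Write $e(F)$ and $\tri(F)$ for the total masses of edges and of triangles, and put
\[
 q(S,X)=\sum_{x\in S}\ \sum_{y\in X\cap N(x)}q(x)q(y).
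\]
A triple $(S,X,\kappa)$ is \emph{small} if $\kappa$ is an integer with $r\le\kappa\le(\log\Lambda)^4$, the set $S\cup X$ is local, and $q(S),q(X)\le e^\kappa$. We consider the condition
\begin{equation}\label{eq:cross}
 q(S,X)\le28r\kappa\,q(S)+2e^{-\kappa}q(X)\qquad\text{for all small }(S,X,\kappa).
\end{equation}
A \emph{split} of $F$ is a weighted graph with a weight-preserving homomorphism to $F$ that is injective on edges. Passing from two sets in a split to their images does not increase $q(S)$ or $q(X)$ and does not decrease $q(S,X)$. Hence splits inherit \eqref{eq:cross}.

\begin{lemma}\label{lem:split}
There is $L_*=L_*(r)\ge\max\{e^{12},e^r\}$ such that the following holds. If $F$ satisfies \eqref{eq:cross} and has loads at most $L$, where $L_*\le L\le5\Lambda$, then $F$ has a split $F'$ with loads at most $\sqrt L$ and
\[
 \tri(F')\ge\left(1-\frac3{\log L}\right)\tri(F)-5L^{-1/2}e(F).
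\]
\end{lemma}

\begin{proof}
Put $J=\lceil5\log^2L\rceil$ and $\kappa=\lceil4J\log L\rceil$. Choose $L_*$ so that $28r\kappa\le\sqrt L-2$. For each vertex $v$, define
\[
 U_1(v)=N(v),\qquad U_{i+1}(v)=U_i(v)\cup\{z:q(N(z)\cap U_i(v))\ge L^{-2}\}.
\]
Then $\one_{U_{i+1}}\le\one_{U_i}+L^2\sum_{y\in U_i}q(y)\one_{N(y)}$, and so $q(U_{i+1})\le(1+L^3)q(U_i)$. It follows that $q(U_J(v))\le e^\kappa L^{-4}q(N(v))$. It also follows that $U_J(v)$ is local, since it lies within distance $J$ of $v$ and $e^\kappa\le Z$.

Let $S(v)$ be the set of $u\in N(v)$ with $q(N(u)\cap U_J(v))>\sqrt L$. Applying \eqref{eq:cross} to $(S(v),U_J(v),\kappa)$ gives $q(S(v))\le L^{-4}q(N(v))$. Delete all edges $uv$ with $u\in S(v)$. This destroys triangles of mass at most $2L^{-3}e(F)$.

Now fix a vertex $u$ of the remaining graph. We remove pieces from its neighborhood, writing $R$ for the set that is left and $e(C)$ for the edge mass inside a set $C$. Suppose that some $v\in R$ has $q(N(v)\cap R)\ge L^{-1/2}$. Put
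\[
 C_1=N(v)\cap R,\qquad C_{i+1}=C_i\cup\{z\in R:q(N(z)\cap C_i)\ge L^{-2}\}.
\]
Since $C_i\subseteq N(u)\cap U_i(v)$ and $u\notin S(v)$, we have $L^{-1/2}\le q(C_i)\le\sqrt L$ for $i\le J$. The numbers $E_i=e(C_i)+1/L$ lie in $[1/L,L]$. Thus some $i<J$ satisfies $E_{i+1}\le L^{2/(J-1)}E_i\le(1+1/\log L)E_i$. The mass of edges between $C_i$ and $R\setminus C_i$ is then at most
\[
 E_{i+1}-E_i+L^{-2}q(R)\le\frac{e(C_i)}{\log L}+2L^{-1/2}q(C_i).
\]
Declare $C_i$ a piece of $u$, remove it from $R$, and repeat. When the procedure stops, $e(R)\le L^{-1/2}q(R)$. So the edges inside $N(u)$ that do not lie inside a piece have mass at most $e(N(u))/\log L+2L^{-1/2}q(N(u))$.

Give $F'$ a vertex $(u,C)$ of weight $q(u)$ for each piece $C$ of each $u$. Join $(u,C)$ to $(v,C')$ if $v\in C$ and $u\in C'$. This is a split with loads at most $\sqrt L$. A triangle lifts to $F'$ if each of its edges lies inside a piece of the opposite vertex. Multiplying the preceding bound by $q(u)$ and summing, we lose further triangle mass at most $3\tri(F)/\log L+4L^{-1/2}e(F)$.
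\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:adjust}]
\emph{The moves.} Let $(S,X,\kappa)$ be small in $(G,W)$, with $S$ and $X$ disjoint, and put $\pi=e^{-3\kappa}$. Apply Lemma~\ref{lem:sparse} to $G[S]$ with weights $W/\pi$ and $M=e^{4\kappa}$. Let $m=1+\xi/\pi$ on $S$, $m=0$ on $X$, and $m=1$ elsewhere. Then $m\le e^{5r\kappa}\le Z$. For $x\in S$ we have $\pi\E f(m(x))\le(1+\pi)5r\kappa$, and the neighbors in $S$ contribute at most $1$ to $\pi\E c_m(x)$. For $x\in X$, the term $f(0)$ and the neighbors in $X$ contribute at most $\pi(1+e^\kappa)$. Thus
\begin{equation}\label{eq:gadget}
 \pi\E c_m(x)\le
 \begin{cases}
 6r\kappa-W(N(x)\cap X),&x\in S,\\
 2e^{-2\kappa}-W(N(x)\cap S),&x\in X,
 \end{cases}
\end{equation}
and $c_m=0$ elsewhere. We use the finite set of all moves that arise in this way.

\smallskip\noindent\emph{Prices.} Suppose that \eqref{eq:adjust} and \eqref{eq:rates} have no nonnegative solution. Farkas' lemma gives nonnegative multipliers $W(x)a(x)$ and $W(x)b(x)$ for these inequalities such that
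\begin{align}
 \sum_xW(x)a(x)T(x)&>B\Lambda\,\Omega+5\Lambda^2\sum_xW(x)b(x),\qquad\text{where }\Omega=\sum_xW(x)a(x),\label{eq:farkas}\\
 \sum_{y\in N(x)}W(y)a(y)&\le\Lambda a(x)+b(x)\qquad\text{for every }x,\label{eq:drop}
\end{align}
and $\sum_xW(x)a(x)c_m(x)+\sum_{x:m(x)\ne1}W(x)b(x)\ge0$ for each of our moves. Call $x$ good if $a(x)>b(x)$. Average the last inequality and use \eqref{eq:gadget}. For small $(S,X,\kappa)$ with $S,X$ disjoint and consisting of good vertices, we obtain
\begin{equation}\label{eq:priced}
 \sum_{x\in S}\sum_{y\in X\cap N(x)}W(x)W(y)(a(x)+a(y))
 \le7r\kappa\sum_{x\in S}W(x)a(x)+3e^{-2\kappa}\sum_{y\in X}W(y)a(y).
\end{equation}

A triangle $xyz$ contributes $2(a(x)+a(y)+a(z))W(x)W(y)W(z)$ to the left side of \eqref{eq:farkas}. By \eqref{eq:drop}, the triangles through a vertex $x$ that is not good contribute at most $5\Lambda^2W(x)b(x)$. It remains to show that the triangles of good vertices contribute $O_r(\Lambda\Omega)$, which contradicts \eqref{eq:farkas} for large $B$.

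For a partition $V_1,V_2,V_3$ of the good vertices, let $\Theta$ be the sum of $a(x_3)W(x_1)W(x_2)W(x_3)$ over triangles with $x_j\in V_j$ and $a(x_1)\le a(x_2)\le a(x_3)$. A uniformly random partition shows that, for some partition, the triangles of good vertices contribute at most $6\cdot27\,\Theta$. Fix such a partition.

\smallskip\noindent\emph{Levels.} Put $\gamma_*=\lceil\log_2(5\Lambda)\rceil$. For integers $i$ and $0\le\gamma\le\gamma_*$, define
\begin{align*}
 X_1&=\{x\in V_1:2^{i-\gamma}\le a(x)<2^{i-\gamma+1}\},\\
 X_2&=\{x\in V_2:2^i\le a(x)<2^{i+1}\},\qquad X_3=\{x\in V_3:a(x)\ge2^i\},
\end{align*}
where the lower bound in $X_1$ is omitted if $\gamma=\gamma_*$. We consider only those $i$ for which $X_2\ne\varnothing$. Let $F=F_{i,\gamma}$ be the tripartite graph formed by the edges of $G$ between these three classes. Give it weights $q=W$ on $X_1\cup X_2$ and $q=2^{-i}aW\ge W$ on $X_3$. By \eqref{eq:drop}, its loads are at most $\Lambda+2(\Lambda+1)\le5\Lambda$. Moreover,
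\begin{equation}\label{eq:budgets}
 \Theta\le\sum_{i,\gamma}2^i\tri(F_{i,\gamma}),\qquad
 \sum_i2^iq(X_2)\le\Omega,\qquad
 \sum_i2^ie(F_{i,\gamma})\le\Lambda\Omega\quad(\gamma<\gamma_*).
\end{equation}
For the last bound, note that for fixed $\gamma<\gamma_*$ an edge $xy$ occurs for at most one $i$, and that $2^iq(x)q(y)\le(a(x)+a(y))W(x)W(y)$ for this $i$.

Divide \eqref{eq:priced} by $2^i$. We have $2^{-i}aW\le2q$ on all of $F$ and $2^{-i}aW\le2^{1-\gamma}q$ on $X_1$. Hence, for small $(S,X,\kappa)$ in $F$ with $S$ and $X$ contained in two different classes,
\begin{equation}\label{eq:classes}
 q(S,X)\le14r\kappa\sigma\,q(S)+e^{-\kappa}q(X),
\end{equation}
where $\sigma=2^{-\gamma}$ if $S\subseteq X_1$ and $\sigma=1$ otherwise. Summing over pairs of classes gives \eqref{eq:cross}. Splits of $F$ inherit the classes and \eqref{eq:classes}.

Starting from $L=5\Lambda$, apply Lemma~\ref{lem:split} as long as $L>2^\gamma L_*$. Each step halves $\log L$. The terms $3/\log L$ therefore sum to at most $1/2$, and the terms $L^{-1/2}$ to at most $2\cdot2^{-\gamma/2}$. We obtain a split $F'$ with loads at most $2^\gamma L_*$ and
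\[
 \tri(F)\le2\tri(F')+20\cdot2^{-\gamma/2}e(F).
\]
If $\gamma=\gamma_*$, no step is made and the last term can be omitted. Put $\kappa=\lceil\log(2^\gamma L_*)\rceil=O_r(\gamma+1)$. For each vertex of $F'$ in the second class, apply \eqref{eq:classes} to its neighbors in the first and third classes. Since the split is injective on edges, this gives
\[
 \tri(F')\le15r\kappa2^{-\gamma}\cdot5\Lambda\,q(X_2).
\]
By \eqref{eq:budgets}, we conclude that $\Theta\le O_r(\Lambda\Omega)\sum_{\gamma\ge0}\bigl((\gamma+1)2^{-\gamma}+2^{-\gamma/2}\bigr)=O_r(\Lambda\Omega)$.
\end{proof}

\section{Evenly spread transversals}\label{sec:spread}

\begin{proposition}\label{prop:spread}
There is $c=c(r)\in(0,1)$ with the following property. Let $H$ be a cover whose parts have sizes between $\ell$ and $n$, where $\ell\ge\sqrt n$. Suppose that
\begin{enumerate}
\item[(a)] $H$ is $K_{1,t,t}$-free and $\Delta(H)\le\ell(\log\ell-125\log Z)$, or
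\item[(b)] $H$ is $K_r$-free and $\Delta(H)\le c\,\ell\log\ell$.
\end{enumerate}
Let $\mathcal S$ be a family of subsets of $V(H)$, each of size at most $n^2$, with no vertex in more than $n^2$ of them. Then $H$ has an independent transversal $I_0$ such that
\[
 |I_0\cap S|\ge\left(1-\frac1Z\right)\sum_{x\in S}\frac1{|P_x|}-Z^{120}\qquad\text{for every }S\in\mathcal S.
\]
\end{proposition}

The proof occupies the rest of this section.

\subsection{The invariants}

Let $A=1$ in case (a). In case (b) let $A=2B+4$, with $B$ from Lemma~\ref{lem:adjust}, and take $c=1/(5A)$. Set
\[
 \varepsilon=Z^{-2},\quad\eta=Z^{-20},\quad\lambda=Z^{-120},\quad\delta=\eta^2Z^6,\quad
 \Lambda=\log\frac{\lambda\ell}A,\quad w_0(x)=\frac A{|P_x|}.
\]
Then $\frac13\log n\le\Lambda\le\log n$. For $h,Y\ge0$ define the potential
\[
 \phi(h,Y)=
 \begin{cases}
 \left(1-\dfrac h\Lambda\right)_+\left(2-\dfrac Y{\Lambda-5}\right)_+&\text{in case (a)},\\[3mm]
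 \dfrac2A\left(1-\dfrac{h+Y}\Lambda\right)_+&\text{in case (b)}.
 \end{cases}
\]
This function takes values in $[0,2]$, is nonincreasing in both variables, and is $1$-Lipschitz in $Y$.

The conclusion is trivial for sets with $w_0(S)<1/\lambda$. We call the other members of $\mathcal S$ \emph{test sets}.

The construction has $\lceil\Lambda/\eta\rceil$ rounds, so $j\delta\le Z^{-13}$ for every round number $j$. After $j$ rounds we have an independent set $I$, a subset $I^*\subseteq I$, and a division of the parts into \emph{open} and \emph{closed} ones. An open part $P$ carries numbers $s(P)\in(0,1]$ and $g(P)\ge0$. Some vertices of open parts are \emph{live}. A live vertex has a weight $w(x)>0$, a share $p(x)>0$, and a counter $h(x)\ge j\eta$. For other vertices $w=p=W=0$. For live $x$ and test sets $S$, put
\[
 W(x)=\frac{1+2g(P_x)}{s(P_x)}\,w(x),\qquad Y(x)=W(N(x)),\qquad
 \Phi(S)=|I^*\cap S|+\sum_{x\in S\text{ live}}\frac{p(x)}{s(P_x)}.
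\]
The open parts and the test sets are called \emph{tracked}. We maintain six conditions.
\begin{enumerate}
\item[(I1)] No live vertex has a neighbor in $I$. The set $I^*$ has at most one vertex in each closed part and none in an open part. Every part that is closed or has $g=0$ meets $I$.
\item[(I2)] Every live $x$ satisfies $w(x)\le w_0(x)e^{h(x)}$ and $p(x)\le w(x)\phi(h(x),Y(x))$.
\item[(I3)] An open part with $g>0$ satisfies $g\le4/\eta$ and $2/g\le\log(Zs)$.
\item[(I4)] Every tracked set satisfies $w(S)\le(1+j\delta)w_0(S)$.
\item[(I5)] Every open part satisfies $|p(P)+\varepsilon-s(P)|\le j\delta$.
\item[(I6)] Every test set satisfies $\Phi(S)\ge(1-\varepsilon)w_0(S)/A-j\delta w_0(S)$.
\end{enumerate}
Initially $I$ is empty, all parts are open, and all vertices are live, with
\[
 s=1,\qquad g=2/\log Z,\qquad h=0,\qquad w=w_0,\qquad p(x)=(1-\varepsilon)/|P_x|.
\]
All loads are at most $(1+4/\log Z)A\Delta(H)/\ell$. This is at most $\Lambda-5$ in case (a), because $\log\ell\le\log^2Z$, and at most $\Lambda/2$ in case (b). Thus $A\phi(0,Y(x))\ge1$, and all six conditions hold.

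Suppose that they also hold after the last round. No vertex is then live, since a live vertex would have $h\ge\Lambda$ and hence $\phi=0$. By (I5), every open part has $s<1/Z$, and so $g=0$ by (I3). Thus every part meets $I$. Choose one vertex of $I$ in each part, using the vertex of $I^*$ when there is one. By (I6), this transversal proves the proposition. It remains to carry out one round.

\subsection{One round}

By (I2), a live vertex has $h(x)<\Lambda$, $w(x)\le\lambda$ and $Y(x)\le2\Lambda$. In case (b) it has $Y(x)\le\Lambda$. By (I3)--(I5), open parts satisfy
\begin{equation}\label{eq:bounds}
 1/s(P)\le2Z^2,\qquad w(P)\le2A,\qquad W(P)\le Z^3/\eta,\qquad w(x)\le W(x)\le\eta\quad(x\in P).
\end{equation}

\noindent\emph{Candidates.} Put $u(x)=\min\{p(x),\eta w(x)\}$, so that $u(x)\ge\eta p(x)/2$. For an open part $P$, put $v=u(P)/s$. By \eqref{eq:bounds}, $v\le1/2$. If $g>0$, then $s>1/Z$ and $p(P)\ge s/2$, so
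\begin{equation}\label{eq:hazard}
 v\ge\eta/4\qquad\text{and}\qquad u(x)/u(P)\le4Z\lambda\quad(x\in P).
\end{equation}
Let $\beta=gv$ if $gv\le1/2$, and let $\beta=1$ otherwise. Independently of the other parts, $P$ is \emph{final} with probability $v$, \emph{provisional} with probability $(1-v)\beta$, and \emph{idle} otherwise. A part that is not idle \emph{fires}: it draws $K$ independent \emph{candidates} from the distribution $u/u(P)$ on $P$. Let $a(x)$ be the probability that $P_x$ fires and $x$ is its first candidate. Since $\beta\le2gv$, we have
\begin{equation}\label{eq:activation}
 a(x)\le\eta W(x),\qquad a(N(x))\le2\eta\Lambda\qquad\text{for live }x.
\end{equation}

A final part becomes closed. For any other open part put $s'=s-u(P)=(1-v)s$. Put $g'=g/(1-gv)$ if the part is idle and $gv\le1/2$, and $g'=0$ otherwise. This preserves (I3). Indeed, if $g'>0$, then $g'\le2g\le1/v\le4/\eta$ and $2/g'=2/g-2v\le\log(Zs')$. Let $Q(P)$ be the ratio of $(1+2g')/s'$ to $(1+2g)/s$, with $Q(P)=0$ for a final part. The definitions give
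\begin{equation}\label{eq:Q}
 0\le Q(P)\le4,\qquad\E Q(P)\le1.
\end{equation}

\noindent\emph{Weights.} In case (b), apply Lemma~\ref{lem:adjust} to the graph of live vertices with weights $W$. In case (a), use no moves and put $\alpha=0$. Activate each move $m$ independently with probability $\eta\rho_m$. For live $x$, let $\nu(x)=1$ if no activated move has $x$ in its support. Let $\nu(x)=m(x)$ if $m$ is the only such move, and $\nu(x)=0$ if there are two or more. Let $\chi(x)$ indicate that no neighbor of $x$ is a first candidate. Put
\[
 M(x)=\frac{\chi(x)\nu(x)}{\E\chi(x)\,\E\nu(x)},\qquad
 w'(x)=(1-\eta\alpha(x))M(x)w(x),\qquad
 h'(x)=h(x)+\eta+\log^+M(x).
\]
Then $\E M(x)=1$ and $0\le M(x)\le2Z$. The new load of $x$ will be at most
\[
 \sum_{y\in N(x)\text{ live}}(1-\eta\alpha(y))\,Q(P_y)M(y)W(y).
\]
Let $\widehat Y(x)$ be the value that this sum would have if $P_x$ were idle and all other choices were unchanged. This can only increase the sum. The variables $w'(x)$, $h'(x)$ and $\widehat Y(x)$ do not depend on the choices of $P_x$.

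\begin{lemma}\label{lem:drift}
Every live $x$ satisfies $\E\bigl[w'(x)\phi(h'(x),\widehat Y(x))\bigr]\ge w(x)\bigl(\phi(h(x),Y(x))-\eta\bigr)$.
\end{lemma}

\begin{proof}
We omit the argument $x$ where possible. The neighbors of $x$ lie in distinct parts, so $\E\chi=\prod_{y\in N(x)}(1-a(y))$. The moves at a vertex have total rate at most $Z$ and values at most $Z$. Separating the events that zero, one, or more of the relevant moves are activated gives
\begin{align*}
 \E\nu(x)&=1+\eta\sum_m\rho_m(m(x)-1)+O(\eta^2Z^3),\\
 \E[\nu(x)\nu(y)]&=1+\eta\sum_m\rho_m(m(x)m(y)-1)+O(\eta^2Z^4).
\end{align*}
Also $\log^+M\le\log(1/\E\chi)+\log^+\nu+\log^+(1/\E\nu)$. The same expansion therefore gives
\begin{equation}\label{eq:entropy}
 \E[M\log^+M]\le\eta Y+\eta\sum_m\rho_mf(m(x))+O(\eta^2Z^5).
\end{equation}

Fix a live neighbor $y$ of $x$, and consider $\E[M(x)Q(P_y)M(y)]$, with $M(y)$ evaluated as in $\widehat Y(x)$. By independence, it is a product of one factor for the moves and one factor for each part. The factor for the moves is
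\[
 \frac{\E[\nu(x)\nu(y)]}{\E\nu(x)\,\E\nu(y)}=1+\eta\sum_m\rho_m(m(x)-1)(m(y)-1)+O(\eta^2Z^5).
\]
A part containing a common neighbor $z$ of $x$ and $y$ gives $1/(1-a(z))$. The part $P_x$ gives $1/(1-a(x))$, and $P_y$ gives at most $1/(1-a(y))$ by \eqref{eq:Q}. Every other part gives at most $1$, because it has at most one first candidate and $1-a(z)-a(z')\le(1-a(z))(1-a(z'))$. By \eqref{eq:bounds} and \eqref{eq:activation}, the product over parts is at most $1+\eta W(N(x)\cap N(y))+O(\eta^2Z)$. Summing over $y$ yields
\begin{equation}\label{eq:load}
 \E[M\widehat Y]\le Y+\eta T(x)+\eta\sum_{y\in N(x)}W(y)\Bigl(\sum_m\rho_m(m(x)-1)(m(y)-1)-\alpha(y)\Bigr)+O(\eta^2Z^6).
\end{equation}
Both error terms are $o(\eta)$.

In case (a), Lemma~\ref{lem:kst} gives $T(x)=o(1)$, so $\E[M\widehat Y]\le Y+o(\eta)$. Whenever $M>0$, the counter $h'$ takes one fixed value $h^+\le h+\eta(Y+2)$. With $Y_0=\Lambda-5$, we obtain
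\[
 \E[M\phi(h',\widehat Y)]\ge\left(1-\frac{h^+}\Lambda\right)_+\left(2-\frac{\E[M\widehat Y]}{Y_0}\right)
 \ge\phi(h,Y)-\frac{\eta(Y+2)(2-Y/Y_0)}\Lambda-\frac{o(\eta)}{Y_0}.
\]
Since $(Y+2)(2-Y/Y_0)\le Y_0+4=\Lambda-1$, the right side is at least $\phi(h,Y)-\eta$.

In case (b), use $(\Lambda-h'-\widehat Y)_+\le\Lambda$, followed by \eqref{eq:entropy}, \eqref{eq:load} and \eqref{eq:adjust}:
\begin{align*}
 (1-\eta\alpha(x))\,\E[M(\Lambda-h'-\widehat Y)_+]
 &\ge\E[M(\Lambda-h'-\widehat Y)]-\eta\Lambda\alpha(x)\\
 &\ge\Lambda-h-Y-\eta(2+Y+B\Lambda).
\end{align*}
As $2+Y+B\Lambda\le A\Lambda/2$, multiplying by $2/(A\Lambda)$ completes the proof.
\end{proof}

\noindent\emph{Shares.} We have $p(x)-u(x)=(p(x)-\eta w(x))_+$. By (I2) and Lemma~\ref{lem:drift}, there is a deterministic $\theta(x)\in[0,1]$ for which
\begin{equation}\label{eq:share}
 p'(x)=\theta(x)w'(x)\phi(h'(x),\widehat Y(x))\qquad\text{satisfies}\qquad\E p'(x)=p(x)-u(x).
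\end{equation}

\noindent\emph{Clashes.} Fix an order of the parts. A vertex is \emph{blocked} if it is adjacent to a candidate of a part earlier than its own. A firing part \emph{clashes} if its first candidate is blocked. Each firing part adds its first unblocked candidate to $I$, if it has one. This vertex also enters $I^*$ if the part is final and does not clash. The set $I$ remains independent.

A live vertex stays live unless its part is closed, its new share is zero, or it is adjacent to a candidate of a clashing part. The surviving vertices and open parts take their primed values. Neighbors of first candidates have new share zero, so no live vertex has a neighbor in $I$. Condition (I2) holds by \eqref{eq:share} and the monotonicity of $\phi$. Condition (I1) holds provided that every firing part with $g>0$ has an unblocked candidate.

\subsection{Concentration}

For a test set $S$, let $\Phi'(S)$ be the sum of $|I^*\cap S|$ before the round, the number of first candidates of final parts that lie in $S$, and $\sum p'(x)/s'(P_x)$ over the previously live $x\in S$ whose parts are not final. A live $x$ is the first candidate of a final part with probability $u(x)/s$. Its part is not final with probability $s'/s$, independently of $p'(x)$. Hence, for tracked sets $S$, open parts $P$, and test sets $S$, respectively,
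\begin{equation}\label{eq:means}
 \E w'(S)\le w(S),\qquad\E p'(P)=p(P)-u(P),\qquad\E\Phi'(S)=\Phi(S).
\end{equation}
These three variables ignore clashes, and the first two also ignore the closing of parts.

Fix a tracked set $S$ and put $\tau=2\Lambda\lambda w_0(S)$. Then
\begin{equation}\label{eq:thin}
 w(N(y)\cap S)\le\tau\quad\text{for live }y,\qquad w(P\cap S)\le\tau\quad\text{for open parts }P\ne S.
\end{equation}
If $S$ is a part, the first bound holds because $y$ has at most one neighbor in $S$, and the second is trivial. If $S$ is a test set, then $\tau\ge2\Lambda$, and both follow from the bounds on $Y(y)$ and $w(P)$.

\begin{lemma}\label{lem:tracking}
For each variable in \eqref{eq:means} associated with $S$, a deviation of more than $\eta^2w_0(S)$ from its mean is rare.
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem:conc}(i), with one variable for each open part and one for each move. The defaults are that the part is idle and that the move is not activated. If $S$ is a part, its own variable has no effect on $w'(S)$ or $p'(S)$, and we omit it. An activated move \emph{touches} its support. A firing part $P$ with first candidate $z$ touches $P\cup N(z)$. Put
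\[
 d(y)=w(y)\one_S(y)+W(y)\,w(N(y)\cap S).
\]
Suppose that one variable changes from its default and now touches $U$. Each term $w'(x)$, $p'(x)$ or $p'(x)/s'$ lies between $0$ and $16Z^3w(x)$. If $x\notin U$, only $\widehat Y(x)$ can change in this term, and it changes by at most $8Z\,W(N(x)\cap U)$. So the total effect is at most $Z^5d(U)$, plus $1$ if we are considering $\Phi'(S)$ and a final part draws its first candidate in $S$.

By \eqref{eq:thin}, $d(N(z))\le3\Lambda\tau$ for live $z$. Hence $d(U)\le3\Lambda Z\tau$ for every local set $U$. By \eqref{eq:bounds}, also $d(P)\le2Z^3\tau/\eta$. Every effect is therefore at most $Z^9\tau/\eta\le Z^{-90}w_0(S)$.

A live vertex is touched by at most $1+2\eta\Lambda+\eta Z\le2$ variables in expectation, and $d(V(H))\le(1+2\Lambda)w(S)$. The expected number of final first candidates in $S$ is at most $2\eta Z^2w(S)$. So the expected effects sum to at most $Z^6w_0(S)$. Lemma~\ref{lem:conc}(i) bounds the probability in question by $2\exp(-Z^4/4)$.
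\end{proof}

\begin{lemma}\label{lem:clash}
Each of the following events is rare.
\begin{enumerate}
\item[(i)] A given part with $g>0$ fires and has no unblocked candidate.
\item[(ii)] For a given tracked set $S$, clashes reduce $p'(S)$, if $S$ is a part, or $\Phi'(S)$, if $S$ is a test set, by more than $\eta^2Z^5w_0(S)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), let $\mu=u/u(P)$ on the given part $P$. The $\mu$-measure of its blocked vertices is at most the sum of $\mu(N(z))$ over the candidates $z$ of other parts. The contributions of different parts are independent and at most $4KZ\lambda$, by \eqref{eq:hazard}. Their total mean is at most $2K\eta\Lambda$, by \eqref{eq:activation}. By Lemma~\ref{lem:conc}(ii), the blocked measure exceeds $1/2$ with probability at most $e^{-K}$. Otherwise all $K$ candidates are blocked with conditional probability at most $2^{-K}$.

For (ii), define $X_P=16Z^3\sum_zw(N(z)\cap S)$ for a firing part $P$, where $z$ runs over its candidates. Add $1$ if $S$ is a test set, $P$ is final, and its first candidate is in $S$. Put $X_P=0$ for an idle part. The reduction is at most the sum of $X_P$ over clashing parts. By \eqref{eq:activation} and \eqref{eq:thin},
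\[
 X_P\le Z^4\tau,\qquad\sum_P\E X_P\le\eta Z^4w_0(S).
\]
For $x\in P$, let $\psi(x)$ be the expectation of $X_P$ times the indicator that $x$ is the first candidate of $P$. Then $\psi(x)\le Z^4\tau a(x)$ and $\psi(V(H))=\sum_P\E X_P$.

Expose the parts in order. The conditional expectations of the losses add up to
\[
 \sum_{x\text{ blocked}}\psi(x)\le\sum_{z\text{ candidate}}\psi(N(z)).
\]
On the right, different parts contribute independently, each at most $2K\eta\Lambda Z^4\tau\le Z^4\tau$. The mean is at most $2K\eta\Lambda\,\psi(V(H))$. Apply Lemma~\ref{lem:conc}(ii) to this sum and then to the losses. Except with probability $2e^{-K}$, the reduction is at most
\[
 8K\Lambda\eta^2Z^4w_0(S)+3KZ^4\tau\le\eta^2Z^5w_0(S).\qedhere
\]
\end{proof}

Attach each event of Lemmas~\ref{lem:tracking} and~\ref{lem:clash} to the parts meeting its tracked set. Locate each move at a part meeting its support. Supports are local, so each event is determined by variables within distance $\log n+3$ of these parts. By Lemma~\ref{lem:local}, some outcome avoids all the events. For this outcome (I1) holds. Conditions (I4)--(I6) hold with $j+1$ in place of $j$, by \eqref{eq:means}, the identity $s'=s-u(P)$, and the bound $A\eta^2(1+Z^5)\le\delta$. This completes the round and proves Proposition~\ref{prop:spread}.\qed

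\section{Proofs of the main theorems}\label{sec:final}

Let $H$ be as in Theorem~\ref{thm:finite}, with $c_r=c(r)/2$. Put $y=\log n-260\sqrt{\log n}$ in case (a) and $y=c_r\log n$ in case (b), so that $\Delta(H)\le yn$. Consider a cover obtained from $H$ by deleting vertices or edges and subdividing parts. Call it \emph{admissible} if, for some $\ell\ge n/Z^{126}$, its parts have size at least $\ell$ and its maximum degree is at most $(y+1)\ell$. Proposition~\ref{prop:spread} applies to every admissible cover.

We must place each color in one of $n$ rows so that adjacent colors, and colors in the same part, lie in different rows. A \emph{cell} is a pair $(x,i)$ consisting of a color and a row. Set
\[
 n_1=\lceil n/Z\rceil,\qquad b=\lceil n/Z^2\rceil,\qquad a=4b,\qquad k=\lceil n/Z^3\rceil.
\]
The bad events below are each attached to one part and determined within distance one of it, so Lemma~\ref{lem:local} applies once they are shown to be rare.

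\subsection{Reserved matchings}

\begin{lemma}\label{lem:reserve}
There are sets $B_P\subseteq A_P\subseteq P$ and $R_P\subseteq\{1,\ldots,n_1\}$ for each part $P$, with $|B_P|=b$, $|A_P|=a+k$ and $|R_P|=a$, and a set $\mathcal K\subseteq\bigcup_P(A_P\times R_P)$ of cells, with the following properties.
\begin{enumerate}
\item[(i)] Every color has at most $(y+\frac14)b$ neighbors in $\bigcup_PB_P$.
\item[(ii)] No two cells of $\mathcal K$ in the same row have adjacent colors.
\item[(iii)] For each part $P$ and row $i$, at most $n/\sqrt Z$ colors of $P$ have a neighbor $x'$ with $(x',i)\in\mathcal K$.
\item[(iv)] If $A_P\setminus B_P\subseteq A'\subseteq A_P$ and $|A'|=a$, then $\mathcal K$ contains a perfect matching between $A'$ and $R_P$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $(A_P,B_P,R_P)$ uniformly at random, independently for different parts. The neighbors of a color lie in distinct parts. By Chernoff's bound and Lemma~\ref{lem:local}, we can ensure (i). We can also ensure that, for each color $x$ and row $i$, at most $a/Z^{2/3}$ neighbors $x'$ of $x$ have $(x',i)\in\bigcup_P(A_P\times R_P)$, since the expected number is at most $10ya/Z$. Fix these sets.

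Select each cell of $\bigcup_P(A_P\times R_P)$ independently with probability $K/a$. Put a selected cell $(x,i)$ in $\mathcal K$ if no cell $(x',i)$ with $x'\in N(x)$ is selected. This gives (ii). Distinct colors in a part have disjoint neighborhoods. For fixed $P$ and $i$, the colors of $P$ therefore have a selected neighbor in row $i$ independently, each with probability at most $K/Z^{2/3}$. So a failure of (iii) for $P$ and $i$ is rare. For the same reason, the cells of $A_P\times R_P$ belong to $\mathcal K$ independently, each with probability at least $K/(2a)$.

If (iv) fails for $P$, Hall's theorem gives $X\subseteq A'$ and $S\subseteq R_P$ with $|X|+|S|=a+1$ and $\mathcal K\cap(X\times S)=\varnothing$. Put $\mu=\min\{|X|,|S|\}$. If $|X|=\mu$, then $|S|\ge a/2$ and $S$ omits fewer than $\mu$ rows of $R_P$. Otherwise replace $X$ by $X\setminus B_P$. This set has size at least $a/4$ and omits fewer than $\mu$ colors of $A_P\setminus B_P$. In either case there are at most $n^{2\mu}$ possible rectangles, and each contains at least $\mu a/4$ cells. The failure probability is thus at most $\sum_{\mu\ge1}2n^{2\mu}e^{-K\mu/8}\le e^{-K/10}$. Apply Lemma~\ref{lem:local}.
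\end{proof}

\subsection{Proof of Theorem~\ref{thm:finite}}

\begin{proof}
Fix the sets from Lemma~\ref{lem:reserve}. We fill the rows in four stages.

\smallskip\noindent\emph{The first rows.} Treat the rows $i\le n_1$ one at a time. For each part $P$ with $i\notin R_P$, retain the unused colors of $P\setminus A_P$ that have no neighbor $x'$ with $(x',i)\in\mathcal K$. At least $(1-2/\sqrt Z)n$ colors remain in each such part, so these sets form an admissible cover. Put an independent transversal of this cover in row $i$. After this stage, each $P\setminus A_P$ has exactly $n-k-n_1$ unused colors.

\smallskip\noindent\emph{The batches.} Let $U$ be the set of unused colors outside $\bigcup_PA_P$, and let $\ell$ be the common size of the sets $U\cap P$. We maintain
\begin{equation}\label{eq:degrees}
 |N(x)\cap U|\le y_\ell\,\ell\qquad\text{for every }x\in V(H),
\end{equation}
with $y_\ell\le y+\frac12$. Initially we can take $y_\ell=yn/\ell=y+o(1)$.

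While $\ell>n/Z^4$, we fill $m=\lceil Z^{121}\rceil$ new rows at once. Give each color of $U$ an independent uniform label from $\{1,\ldots,m\}$. By Chernoff's bound and Lemma~\ref{lem:local}, we can ensure that each label occurs $(1\pm1/Z)\ell/m$ times in each $U\cap P$. We can also ensure that each color of $U$ has at most $(y_\ell+\frac14)\ell/m$ neighbors with its own label. Subdivide each $U\cap P$ by label, and keep only the edges between equal labels. The resulting cover is admissible.

Apply Proposition~\ref{prop:spread} with the sets $N(x)\cap U$, $x\in V(H)$. Sorted by label, the transversal gives $m$ disjoint independent transversals of $H$, which we use as the new rows. A set $N(x)\cap U$ of size $d\le y_\ell\ell$ shrinks to size at most
\[
 d\left(1-\Bigl(1-\frac2Z\Bigr)\frac m\ell\right)+Z^{120}\le y_\ell(\ell-m)+\frac{3m\log n}Z.
\]
So \eqref{eq:degrees} holds for $\ell-m$ with $y_{\ell-m}=y_\ell+3m\log n/(Z(\ell-m))$. The terms $m/(\ell-m)$ sum to at most $2\log n$ over all batches. Hence $y_\ell=y+o(1)$ throughout.

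\smallskip\noindent\emph{The last rows.} Now $\ell\le n/Z^4$, and exactly $z=k+\ell$ rows remain. Select each cell $(x,i)$, with $x\in U$ and $i$ a remaining row, independently with probability $K/z$. Keep a selected cell if no other selected cell in its row has a color in $N(x)\cup P_x$. By \eqref{eq:degrees}, such a competing cell exists with probability at most $(y+2)K\ell/z\le(y+2)K/Z$. Different rows are independent, so a given $x\in U$ has no kept cell with probability at most $e^{-K/2}$.

For a fixed part $P$ and row $i$, the colors of $B_P$ have a selected neighbor in row $i$ independently. By \eqref{eq:degrees}, each does so with probability at most $(y+1)K/Z$. It is therefore rare that more than $b/\sqrt Z$ of them do. By Lemma~\ref{lem:local}, we can avoid all these events. Place each $x\in U$ in the row of one of its kept cells.

Complete these rows one at a time. For each part $P$ that has no color in the current row, retain the unused colors of $B_P$ with no neighbor in that row. There are at least $b-k-b/\sqrt Z\ge(1-2/\sqrt Z)b$ of them. By Lemma~\ref{lem:reserve}(i), these sets form an admissible cover. Add one of its independent transversals to the row.

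\smallskip\noindent\emph{The reserved rows.} Each part $P$ has now used all of $P\setminus A_P$ and exactly $z-\ell=k$ colors of $B_P$. It has a color in every row outside $R_P$. By Lemma~\ref{lem:reserve}(iv), its $a$ unused colors can be matched to $R_P$ through cells of $\mathcal K$. These placements do not conflict with each other, by Lemma~\ref{lem:reserve}(ii). They do not conflict with the colors placed in the first stage, by the choice of the colors retained there. The $n$ rows now form a full packing.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}
We apply Theorem~\ref{thm:finite} with $n=k$, where $k$ is again the part size in Theorem~\ref{thm:main}.

In case (a), put $k_0=D/(\log D-270\sqrt{\log D})$. For large $D$ we have $\log D-\log\log D\le\log k_0\le\log D$, and so
\[
 k_0\bigl(\log k_0-260\sqrt{\log k_0}\bigr)\ge k_0\bigl(\log D-270\sqrt{\log D}\bigr)=D.
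\]
The function $u(\log u-260\sqrt{\log u})$ is increasing for large $u$. Hence Theorem~\ref{thm:finite}(a) applies to every integer $k\ge k_0$.

In case (b), take $C_r\ge\max\{1,2/c_r\}$ large enough that Theorem~\ref{thm:finite}(b) holds for all $n\ge C_r$. If $k\ge C_rD/\log D$, then $k\ge C_r$ and $k\ge\sqrt D$. Therefore $c_rk\log k\ge c_rC_rD/2\ge D$, and Theorem~\ref{thm:finite}(b) gives a full packing.
\end{proof}

\end{document}
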